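\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[all,cmtip]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\smsh}{\wedge}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Fun}{\operatorname{Fun}}\new\newcommand{\fib}{\operatorname{fib}}
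\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Sharp $E_n$-structures on Moore spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for an odd prime $p$ and $1 \leq q \leq p-2$, the Moore spectrum $\Sph/p^q$ admits an $E_n$-algebra structure if and only if $n \leq 2q-2$. Existence was previously known for $n \leq q-1$, by work of Burklund. Our existence theorem applies to the quotient of any $p$-local $E_\infty$-ring by a power of an element of even degree, and our non-existence theorem holds for every $q$. We use the Koszul self-duality of the $E_n$-operad to express the obstruction groups in terms of free $E_n$-algebras. In a universal graded example these groups vanish because of homological stability for symmetric groups. In the other direction we compute the obstruction in arity $p$ using $K$-theory.
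\end{abstract}

\maketitle

\section{Introduction}

Our main result determines exactly how commutative a Moore spectrum can be, once the prime is large compared with the exponent.

\begin{theorem} \label{thm:1}
Let $p$ be an odd prime and let $1 \leq q \leq p-2$. The Moore spectrum $\Sph/p^q$ admits the structure of an $E_n$-algebra if and only if
\[ n \leq 2q-2. \]
\end{theorem}

Here $n \geq 1$, and an $E_n$-algebra is a unital algebra in spectra over the little $n$-discs operad. For example, at every prime $p \geq 5$, the spectrum $\Sph/p^2$ is an $E_2$-algebra but not an $E_3$-algebra, and $\Sph/p^3$ is an $E_4$-algebra but not an $E_5$-algebra.

In this introduction we recall the history of the problem, state the two more general results from which Theorem~\ref{thm:1} follows, and describe their proofs.

\subsection*{Multiplications on Moore spectra}

The quotient of a commutative ring by an element is again a commutative ring. The Moore spectra are the basic examples showing that this fails in stable homotopy theory. Their multiplications were studied by Araki and Toda~\cite{araki/toda} and by Oka~\cite{oka}. Toda~\cite{toda} showed that $\Sph/p$ has no $A_p$-structure, and so is not an $E_1$-algebra; see also Angeltveit~\cite{angeltveit}. Bhattacharya~\cite{bhattacharya} showed that $\Sph/p^q$ is an $A_m$-algebra for values of $m$ that grow with $q$. No Moore spectrum $\Sph/p^q$ is an $E_\infty$-algebra, since an $E_\infty$-ring in which a power of $p$ vanishes is $K(1)$-acyclic~\cite{mathew/naumann/noel}.

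The first $E_n$-structures on Moore spectra were constructed by Burklund.

\begin{theorem}[Burklund~\cite{burklund}] \label{thm:burklund}
For an odd prime $p$, the spectrum $\Sph/p^q$ admits an $E_n$-algebra structure whenever $n \leq q-1$.
\end{theorem}

Burklund also treats the prime $2$, generalized Moore spectra, and quotients in other stable $\infty$-categories. His theorem makes it meaningful to ask for the largest $n$ for which $\Sph/p^q$ is an $E_n$-algebra. To our knowledge, that number was not previously known in any case with $q \geq 2$. Theorem~\ref{thm:1} determines it, for each $q$, at all but finitely many primes.

\subsection*{Quotients of commutative ring spectra}

The existence half of Theorem~\ref{thm:1} uses nothing special about the sphere spectrum. Put
\[ \kappa := 2 - \frac{2}{p} - \frac{2}{p^2}. \]

\begin{theorem} \label{thm:2}
Let $p$ be an odd prime, let $R$ be a $p$-local $E_\infty$-ring, and let $z \in \pi_{2d}R$. Suppose that the positive integers $n$ and $q$ satisfy
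\begin{equation} \label{eq:range} \kappa q \geq \begin{cases} n+1 & \text{if $n$ is odd}; \\ n + 2/p & \text{if $n$ is even}. \end{cases} \end{equation}
Then $R/z^q$ admits the structure of an $E_n$-algebra in $R$-modules.
\end{theorem}

The condition (\ref{eq:range}) holds for $n = 2q-2$ when $q \leq p-2$. The structure we construct is compatible with base change and with the reduction maps $R/z^{q+1} \to R/z^q$. For the other half of Theorem~\ref{thm:1} we need no restriction on $q$.

\begin{theorem} \label{thm:3}
For an odd prime $p$ and any $q \geq 1$, the spectrum $\Sph/p^q$ does not admit an $E_{2q-1}$-algebra structure.
\end{theorem}

\subsection*{Koszul duality and obstruction theory}

Ching and Salvatore~\cite{ching/salvatore} proved that the stable $E_n$-operad is Koszul dual to its own $n$-fold desuspension. The bar construction on an operad records the cells that are needed to build it. Their theorem therefore says that the cells of $E_n$ are dual to $E_n$ itself.

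For a quotient $R/v$ with $v \in \pi_0R$, it follows that the obstructions to an $E_n$-structure lie in the $R/v$-homology of the free $E_n$-algebra on the sphere $S^{-n-1}$, which is accessible through the calculations of F.~Cohen. We use only the equivariant equivalence in each arity, which goes back to Salvatore's thesis, and not its compatibility with composition. An obstruction theory with the same groups, built by attaching cells to algebras, appears in~\cite[\S2]{burklund}. We use the version given by the arity filtration of G\"oppl and Weiss~\cite{goppl/weiss}, because Theorem~\ref{thm:3} requires us to control \emph{all} partial structures.

\subsection*{Applications and future directions}

Theorem~\ref{thm:2} applies to Lubin--Tate theories. For $p \geq 5$, the quotient $E/(p^2,u_1^2,\dots,u_{h-1}^2)$ of a Lubin--Tate theory of any height $h$ is an $E_2$-algebra; see Corollary~\ref{cor:LT}.

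For $q \geq p-1$ we do not obtain an exact answer. If $N(p,q)$ denotes the largest $n$ for which $\Sph/p^q$ is an $E_n$-algebra, then Theorems~\ref{thm:2} and~\ref{thm:3} give
\[ \lfloor \kappa q \rfloor - 1 \leq N(p,q) \leq 2q-2 \]
for all odd $p$ and all $q$. Since $\kappa > 1$, the lower bound recovers Theorem~\ref{thm:burklund}. We show in Proposition~\ref{prop:limit} that, for general rings, the slope $\kappa$ cannot be increased beyond $2-2/p$. A proof that $N(p,q) = 2q-2$ for all $q$ would therefore have to use special properties of the element $p$. We prove nothing at the prime $2$.

\subsection*{Outline of our approach}

In Section~\ref{sec:tower} we filter the space of $E_n$-structures on an object by arity, and in Section~\ref{sec:bar} we identify the layers of the resulting tower.

The obstruction groups for $\Sph/p^q$ involve stable stems in arbitrarily high degrees, and they do not vanish. Burklund's idea is to lift the problem to a category with an additional grading, in which the corresponding groups do vanish. We follow that strategy, but in place of his synthetic spectra we use graded modules over a free $E_\infty$-ring. The necessary estimates are in Section~\ref{sec:vanishing}, and Theorem~\ref{thm:2} is proved in Section~\ref{sec:existence}.

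The proof of Theorem~\ref{thm:3} has two steps. In arities less than $p$ the Moore spectrum has a standard structure, and in Section~\ref{sec:arity-p} we show that this structure does not extend to arity $p$ when $n = 2q-1$. The calculation is a form of the classical fact that the Kahn--Priddy map has order $p^q$ on the $2q(p-1)$-skeleton of $B\Sigma_p$, compare~\cite{gray} and~\cite{mahowald/ravenel}. There can be other structures in arities less than $p$, and in Section~\ref{sec:nonexistence} we show that they all have the same obstruction. Section~\ref{sec:compatibility} contains some complements.

\subsection*{The free commutative ring}

The gain over Theorem~\ref{thm:burklund} comes from one object: the free $E_\infty$-ring
\[ A = \bigvee_{a \geq 0} \Sigma^\infty_+ B\Sigma_a \]
on a class $z$ of degree $0$, graded by the weight $a$. The weight $a$ part of $A/z$ is the cofibre of $B\Sigma_{a-1} \to B\Sigma_a$. It is highly connected by homological stability for symmetric groups~\cite{nakaoka}, and at an odd prime its connectivity is about $\kappa a$. The arity $r$ obstruction for $A/z^q$ lives in weight $qr$ and in degree at most about $(n+1)r$, so it vanishes when $\kappa q \geq n+1$. For even $n$ the free $E_n$-algebra on $S^{-n-1}$ has a vanishing line of its own, and this provides the extra room needed for Theorem~\ref{thm:1}. The view of homological stability as a vanishing line in a graded algebra is taken from Galatius, Kupers and Randal-Williams~\cite{gkrw}.

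\subsection*{A note on notation}

Throughout, $p$ is an odd prime and all spectra are $p$-local. We write $\Map$ for mapping spaces and $\map$ for mapping spectra. The reduced standard real representation of $\Sigma_r$, of dimension $r-1$, is denoted $\rho$. For $1 \leq n \leq \infty$ we write
\[ D_{n,r}(Z) := (E_n(r)_+ \smsh Z^{\smsh r})_{h\Sigma_r} \]
for the weight $r$ part of the free $E_n$-algebra on a spectrum $Z$.

\section{The arity tower} \label{sec:tower}

Let $\C$ be a stable, presentably symmetric monoidal $\infty$-category with unit $\one$. In all our examples $\C$ is $p$-local.

\begin{definition}
A \emph{pointed object} of $\C$ is an object $X$ with a map $u: \one \to X$. We write $\bar{X}$ for the cofibre of $u$, and $\M^n(X)$ for the space of $E_n$-algebra structures on $X$ with unit $u$.
\end{definition}

An $\infty$-operad $P$ is \emph{reduced} if it has one colour and the spaces $P(0)$ and $P(1)$ are contractible. The operad $E_n$ is reduced in this sense. Composition with nullary operations makes $S \mapsto P(S)$ a contravariant functor on the subsets of $\underline{r} = \{1,\dots,r\}$.

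\begin{definition} \label{def:PX}
For a pointed object $X$, the spaces $\Map(X^{\otimes S},X)$ are contravariant in $S$ by means of $u$. We let $P_X(S)$ be the fibre of
\[ \Map(X^{\otimes S},X) \to \holim_{S' \subseteq S, \; |S'| \leq 1} \Map(X^{\otimes S'},X) \]
over the point given by $u$ and the identity maps.
\end{definition}

These spaces form the \emph{reduced endomorphism operad} of Schlank and Yanovski \cite[\S2]{schlank/yanovski}. Its universal property is that, for each reduced operad $O$, the space $\Map(O,P_X)$ is the space of $O$-algebra structures on the pointed object $X$. In particular $\M^n(X) \simeq \Map(E_n,P_X)$.

Write $\Map_{\leq r}(O,P)$ for the derived mapping space between the truncations of two reduced operads to arities at most $r$. Write $\partial O(r)$ for the homotopy colimit of the decomposable operations of arity $r$. For $O = E_n$, the map $\partial O(r) \to O(r)$ is modelled by the inclusion of the boundary in the Fulton--MacPherson manifold $F_n(r)$.

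\begin{theorem}[G\"oppl--Weiss~\cite{goppl/weiss}] \label{thm:GW}
Let $O$ and $P$ be reduced operads. The space $\Map(O,P)$ is the homotopy limit of the spaces $\Map_{\leq r}(O,P)$, and $\Map_{\leq 1}(O,P)$ is contractible. For $r \geq 2$, a point of $\Map_{\leq r-1}(O,P)$ determines a $\Sigma_r$-equivariant square
\[ \xymatrix{ \partial O(r) \ar[r] \ar[d] & P(r) \ar[d] \\ O(r) \ar[r] \ar@{-->}[ur] & \holim_{S \subsetneq \underline{r}} P(S), } \]
and $\Map_{\leq r}(O,P)$ is naturally the space of such points together with an equivariant lift as indicated.
\end{theorem}

\begin{definition}
We write $\M^n_r(X) := \Map_{\leq r}(E_n,P_X)$. The functor $\Map_{\leq r}(E_n,-)$ is accessible and preserves limits, so it is corepresented by a reduced operad $E_n^{\leq r}$. Thus $\M^n_r(X)$ is the space of $E_n^{\leq r}$-algebra structures on the pointed object $X$. For $r \geq 2$ and any object $Z$ of $\C$, we define a spectrum
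\[ T^n_r(X;Z) := \map\left(F_n(r)/\partial F_n(r), \; \map_{\C}(\bar{X}^{\otimes r},Z)\right)^{h\Sigma_r}, \]
and we abbreviate $T^n_r(X;X)$ to $T^n_r(X)$.
\end{definition}

\begin{proposition} \label{prop:tower}
We have $\M^n(X) \simeq \holim_r \M^n_r(X)$ and $\M^n_1(X) \simeq *$. For $r \geq 2$ there is a fibre sequence
\[ \M^n_r(X) \longrightarrow \M^n_{r-1}(X) \xrightarrow{\;\theta_r\;} \Omega^\infty \Sigma T^n_r(X). \]
It is natural with respect to exact symmetric monoidal functors, and with respect to restriction along $E_{n-1} \to E_n$.
\end{proposition}
\begin{proof}
Let $\Lambda := \hocolim_{S \subsetneq \underline{r}} X^{\otimes S}$. The cofibre of $\Lambda \to X^{\otimes r}$ is $\bar{X}^{\otimes r}$. As $S$ varies, the targets of the maps in Definition~\ref{def:PX} form a strongly cartesian $r$-cube, which is cartesian since $r \geq 2$. Hence the map $P_X(r) \to \holim_{S \subsetneq \underline{r}} P_X(S)$ is a base change of the first map in the equivariant fibre sequence
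\[ \Map(X^{\otimes r},X) \to \Map(\Lambda,X) \to \Omega^\infty \Sigma \map_{\C}(\bar{X}^{\otimes r},X). \]
The square in Theorem~\ref{thm:GW} thus gives an equivariant map from $F_n(r)$ to the last of these spaces, with a nullhomotopy on $\partial F_n(r)$. That is a point of $\Omega^\infty\Sigma T^n_r(X)$, which defines $\theta_r$. A lift in the square is the same as an extension of the nullhomotopy over $F_n(r)$. Each step of the construction is natural in the stated sense.
\end{proof}

We also need an obstruction theory for maps. Give $\Fun(\Delta^1,\C)$ the pointwise tensor product. A map $f: X \to X'$ of pointed objects of $\C$ is a pointed object of this category. An algebra structure on $f$ consists of algebra structures on $X$ and $X'$ and a refinement of $f$ to a map of algebras. The formula for mapping spectra in an arrow category gives
\begin{equation} \label{eq:arrow} T^n_r(f) \simeq T^n_r(X) \times_{T^n_r(X;X')} T^n_r(X'). \end{equation}
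In particular, the fibre of $T^n_r(f) \to T^n_r(X')$ is $T^n_r(X;\fib f)$.

\begin{proposition} \label{prop:maps}
Let $X$ and $X'$ be $E_n^{\leq r}$-algebras, and let $f: X \to X'$ be a map of $E_n^{\leq r-1}$-algebras. There is a class
\[ o(f) \in \pi_0 T^n_r(X;X') \]
that vanishes if and only if $f$ refines to a map of $E_n^{\leq r}$-algebras. For a map $g: X' \to X''$ of $E_n^{\leq r}$-algebras, we have $o(gf) = g_*o(f)$.
\end{proposition}
\begin{proof}
The given structures on $X$ and $X'$ provide a nullhomotopy of the image of the obstruction $\theta_r$ for $f$ in $\Omega^\infty\Sigma(T^n_r(X) \times T^n_r(X'))$. By (\ref{eq:arrow}), this lifts $\theta_r$ to a point of $\Omega^\infty T^n_r(X;X')$, whose component is $o(f)$. For the last claim, make the same construction in $\Fun(\Delta^2,\C)$, relative to the structures on $X$ and on $g$. The result is a class in $\pi_0T^n_r(X;X')$ whose images under the identity and under $g_*$ are $o(f)$ and $o(gf)$, respectively.
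\end{proof}

\section{The bar construction on \texorpdfstring{$E_n$}{En}} \label{sec:bar}

Let $U_n(r) \subseteq \R^n \otimes \rho$ be the open set of configurations of $r$ distinct points in $\R^n$ with centre of mass at the origin. The interior of $F_n(r)$ is $U_n(r)$ modulo positive scaling, so that
\[ \Sigma \left(F_n(r)/\partial F_n(r)\right) \cong U_n(r)^+, \]
compatibly with the inclusions $\R^{n-1} \subseteq \R^n$. This one-point compactification is a model for the arity $r$ term of the bar construction on $E_n$. The self-duality theorem has the following consequence in that arity.

\begin{theorem}[Ching--Salvatore~\cite{ching/salvatore}] \label{thm:CS}
For $r \geq 2$, there is an equivalence of spectra with $\Sigma_r$-action
\[ \map(U_n(r)^+,\Sph) \simeq S^{-n\rho} \smsh E_n(r)_+. \]
\end{theorem}

\begin{proposition} \label{prop:layers}
Suppose that $\map_{\C}(\bar{X}^{\otimes r},Z)$ is $\Sigma_r$-equivariantly equivalent to $\map((S^{e+1})^{\smsh r},Z')$, where $e$ is an integer and $Z'$ is a spectrum with trivial action. Then
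\[ T^n_r(X;Z) \simeq \Sigma^{n+1} D_{n,r}(S^{-n-1-e}) \smsh Z'. \]
\end{proposition}
\begin{proof}
The pair $(F_n(r),\partial F_n(r))$ is a finite free $\Sigma_r$-CW pair, so we may replace the homotopy fixed points in the definition of $T^n_r$ with homotopy orbits. By Theorem~\ref{thm:CS}, we obtain the homotopy orbits of
\[ \Sigma S^{-n\rho} \smsh E_n(r)_+ \smsh (S^{-1-e})^{\smsh r} \smsh Z'. \]
The claim follows because $S^{-n\rho} \simeq S^n \smsh (S^{-n})^{\smsh r}$.
\end{proof}

In low arities it is easier to work directly with the bar construction.

\begin{definition} \label{def:Y}
The \emph{obstruction spectra} are
\[ Y^n_r := \Sigma^{-1} \left(U_n(r)^+ \smsh S^\rho\right)_{h\Sigma_r}. \]
In the situation of Proposition~\ref{prop:layers} with $e = 0$, we have
\[ \Sigma T^n_r(X;Z) \simeq \map(Y^n_r,Z'), \]
so that $\theta_r$ gives a class in $[Y^n_r,Z']$. Restriction from $E_n$ to $E_{n-1}$ corresponds to the evident map $Y^{n-1}_r \to Y^n_r$.
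\end{definition}

\begin{notation}
For $k \geq 0$ we write $\Th_k$ for the Thom spectrum $(S^{k\rho})_{h\Sigma_p}$. The inclusions of representations give maps $\Th_k \to \Th_{k+1}$. We write $B$ for the reduced suspension spectrum of $B\Sigma_p$.
\end{notation}

\begin{proposition} \label{prop:Y}
After localization at $p$, the following statements hold.
\begin{enumerate}
  \item For $2 \leq r < p$, the spectrum $Y^n_r$ is a sphere of dimension $(n+1)(r-1)-1$ if $n$ is odd, and is contractible if $n$ is even.
  \item We have $Y^n_p \simeq \fib(\Th_1 \to \Th_{n+1})$, naturally in $n$.
  \item The map $\Sigma^\infty_+B\Sigma_p = \Th_0 \to \Th_1$ identifies $\Th_1$ with $B$.
  \item We have $Y^1_p \simeq S^{2p-3}$. For odd $n \geq 3$, the cofibre of $Y^{n-1}_p \to Y^n_p$ is a sphere of dimension $(n+1)(p-1)-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Stratify $\R^n \otimes \rho$ by the partitions $\pi$ of $\underline{r}$, where the stratum $U_\pi$ consists of the tuples whose coordinates coincide exactly in the pattern $\pi$. Suppose that $\pi$ has a block with at least two elements, and that each block has fewer than $p$ elements. The Young subgroup $\Sigma_\pi$ then has order prime to $p$. It acts trivially on $U_\pi$, and by a nontrivial sign on the homology of $S^\rho$. So $U_\pi^+ \smsh S^\rho$ has contractible homotopy orbits for $\Sigma_\pi$, and hence also for the stabilizer of $\pi$, in which $\Sigma_\pi$ is normal.

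When $r < p$, this argument applies to every stratum other than $U_n(r)$. The collapse map $S^{n\rho} \to U_n(r)^+$ therefore induces an equivalence
\[ \Sigma^{-1}(S^{(n+1)\rho})_{h\Sigma_r} \simeq Y^n_r, \]
which gives (1). When $r = p$, it applies to every stratum other than $U_n(p)$ and the origin. We then use the collapse map $S^{n\rho}/S^0 \to U_n(p)^+$, which is natural in $n$, to get (2).

The fibre of $\Th_k \to \Th_{k+1}$ is $(S(\rho)_+ \smsh S^{k\rho})_{h\Sigma_p}$, where $S(\rho)$ is the unit sphere. In the Coxeter triangulation of $S(\rho)$, the stabilizer of each simplex is a proper Young subgroup, so has order prime to $p$. The homology of the fibre is therefore computed by the coinvariants of the simplicial chains, twisted by the $k$th power of the sign and shifted by $k(p-1)$. For $k = 0$ we get the chains on a single simplex, which gives (3). For odd $k$, only the free orbit of $(p-2)$-simplices contributes, so the fibre is a sphere of dimension $(k+1)(p-1)-1$. Together with (2), this gives (4).
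\end{proof}

\section{Vanishing lines for free algebras} \label{sec:vanishing}

We need only the following part of the calculation of the homology of free $E_n$-algebras. We refer to the index $r$ as the \emph{weight}.

\begin{theorem}[{\cite[I.4 and III.3]{clm}, \cite[IX.2]{bmms}}] \label{thm:cohen}
Let $k$ be an integer. Suppose either that $n = \infty$, or that $n$ is finite and $n+k$ is odd. Then $\bigoplus_r H_*(D_{n,r}(S^k);\F_p)$ is a free graded-commutative algebra. One generator is the fundamental class $t$, of weight $1$ and degree $k$. The others are certain iterated operations $\beta^\epsilon Q^s x$, where $x$ is itself a generator, $\epsilon \in \{0,1\}$ and $2s > |x|$. Such a class has weight $p\wt(x)$ and degree $|x| + 2s(p-1) - \epsilon$.
\end{theorem}

For finite $n$, the parity condition ensures that the Browder bracket $[t,t]$ vanishes, and we include Cohen's top operations $\xi$ and $\zeta$ among the $\beta^\epsilon Q^s$. The case $k \leq 0$ follows from the case $k > 0$ by the Thom isomorphism.

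\begin{definition}
The \emph{normalized degree} of a homogeneous class $x$ is
\[ \|x\| := |x| - k\wt(x). \]
For a real number $\lambda$, the \emph{$\lambda$-defect} of $x$ is $\delta_\lambda(x) := \|x\| - \lambda\wt(x)$. Both quantities are additive on products.
\end{definition}

\begin{lemma} \label{lem:defect}
Let $y = \beta^\epsilon Q^s x$ be one of the generators in Theorem~\ref{thm:cohen}. If $\delta_\lambda(x) \geq -(p-2)/p$, then $\delta_\lambda(y) \geq 0$.
\end{lemma}
\begin{proof}
Since $2s \geq |x|+1$, we have $|y| \geq p|x| + p-2$. Since $\wt(y) = p\wt(x)$, it follows that $\delta_\lambda(y) \geq p\,\delta_\lambda(x) + p-2$.
\end{proof}

\begin{proposition} \label{prop:stability}
Let $n = \infty$ and let $k$ be even. A nonzero monomial $m$ in the generators other than $t$ satisfies
\[ \|m\| \geq \kappa \wt(m) - \frac{p-2}{p}. \]
\end{proposition}
\begin{proof}
The generator $x_0 = \beta Q^{k/2+1}t$ has weight $p$ and normalized degree $2p-3$. So
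\[ \delta_\kappa(x_0) = (2p-3) - \left(2p-2-\frac{2}{p}\right) = -\frac{p-2}{p}. \]
The other generators of weight $p$ have normalized degree at least $2p-2$, and so have positive defect. By Lemma~\ref{lem:defect} and induction, every generator of higher weight has nonnegative defect. Finally, $x_0$ has odd degree, so it occurs at most once in $m$.
\end{proof}

\begin{proposition} \label{prop:dual-stability}
Let $n$ be finite and let $n+k$ be odd. Put $\mu_n := 0$ if $n$ is odd, and $\mu_n := (p-2)/p$ if $n$ is even. Then
\[ H_j(D_{n,r}(S^k);\F_p) = 0 \quad \text{for $j < kr + \mu_n(r-1)$}. \]
\end{proposition}
\begin{proof}
Take $\lambda = \mu_n$. The defect of $t$ is $-\mu_n$, so all other generators have nonnegative defect by Lemma~\ref{lem:defect}. If $n$ is even, then $t$ has odd degree and occurs at most once in a nonzero monomial. In either case each nonzero monomial has defect at least $-\mu_n$, as required.
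\end{proof}

\section{Proof of the existence theorem} \label{sec:existence}

We work with $\Z$-graded spectra, under Day convolution. We write $Z_a$ for the weight $a$ part of a graded spectrum $Z$, and $S^k(a)$ for the sphere $S^k$ placed in weight $a$.

\begin{definition} \label{def:A}
Fix an integer $d$. Let $A$ be the free graded $E_\infty$-ring on $S^{2d}(1)$, so that $A_a = D_{\infty,a}(S^{2d})$, and let $z$ be its generator. In the $\infty$-category of graded $A$-modules, we have pointed objects
\[ A/z^q := \operatorname{cofibre}\left(z^q: A \otimes S^{2dq}(q) \to A\right) \]
and reduction maps $A/z^{q'} \to A/z^q$ for $q' \geq q$.
\end{definition}

In the notation of Proposition~\ref{prop:dual-stability}, the condition (\ref{eq:range}) says that
\[ \kappa q \geq n+1-\mu_n. \]

\begin{proposition} \label{prop:connected}
Suppose that $n$ and $q$ satisfy (\ref{eq:range}). Then, for all $r \geq 2$ and $q' \geq q$, we have
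\[ \pi_i T^n_r(A/z^{q'};A/z^q) = 0 \quad \text{for $i \leq 0$}. \]
\end{proposition}
\begin{proof}
Let $X = A/z^{q'}$ and $e = 2dq'$. Then $\bar{X} \simeq A \otimes S^{e+1}(q')$ is a free $A$-module. The $r$th tensor power of $S^{e+1}(q')$ is $(S^{e+1})^{\smsh r}$, with its permutation action, placed in weight $q'r$. So Proposition~\ref{prop:layers} gives
\begin{equation} \label{eq:layer} T^n_r(A/z^{q'};A/z^q) \simeq \Sigma^{n+1}D_{n,r}(S^{-n-1-e}) \smsh (A/z^q)_{q'r}. \end{equation}
We estimate the mod $p$ homology of each factor.

By Proposition~\ref{prop:dual-stability}, the homology of the first factor lies in degrees at least
\[ (n+1) - (n+1+e)r + \mu_n(r-1) = -er - (n+1-\mu_n)(r-1). \]

By Theorem~\ref{thm:cohen}, multiplication by $z$ is injective on $H_*(A;\F_p)$. So the homology of the second factor has a basis of monomials $z^jm$, where $0 \leq j \leq q-1$ and $m$ does not involve $z$. We have
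\[ \wt(m) = q'r-j \geq q(r-1)+1. \]
By Proposition~\ref{prop:stability}, the degree of $z^jm$ is at least
\[ er + \kappa\left(q(r-1)+1\right) - \frac{p-2}{p} = er + \kappa q(r-1) + 1 - \frac{2}{p^2}. \]

Adding the two bounds, we see that the homology of (\ref{eq:layer}) lies in degrees at least
\[ \left(\kappa q - (n+1-\mu_n)\right)(r-1) + 1 - \frac{2}{p^2} > 0. \]
The spectrum (\ref{eq:layer}) is $p$-local, bounded below and of finite type, so the Hurewicz theorem completes the proof.
\end{proof}

\begin{theorem} \label{thm:universal}
Suppose that $n$ and $q$ satisfy (\ref{eq:range}). Then the space $\M^n(A/z^q)$ of $E_n$-algebra structures on $A/z^q$, in graded $A$-modules, is nonempty and connected.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:connected}, the space $\Omega^\infty\Sigma T^n_r(A/z^q)$ is simply connected for all $r \geq 2$. By Proposition~\ref{prop:tower}, each map in the tower $\M^n_r(A/z^q)$ therefore has nonempty connected fibres. So each stage is nonempty and connected, and the maps are surjective on fundamental groups. The homotopy limit of such a tower is nonempty and connected.
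\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The functor $Z \mapsto \bigvee_a Z_a$ that forgets the grading is symmetric monoidal and preserves colimits. It takes $A$ to the free $E_\infty$-ring on $S^{2d}$, and the class $z \in \pi_{2d}R$ determines a map from that ring to $R$. Base change now gives an exact symmetric monoidal functor from graded $A$-modules to $R$-modules. It takes $A/z^q$ to $R/z^q$, so the result follows from Theorem~\ref{thm:universal}.
\end{proof}

\begin{corollary} \label{cor:exist}
If $2 \leq q \leq p-2$, then $R/z^q$ is an $E_{2q-2}$-algebra for all $R$ and $z$ as in Theorem~\ref{thm:2}. In particular, $\Sph/p^q$ is an $E_{2q-2}$-algebra.
\end{corollary}
\begin{proof}
We check (\ref{eq:range}) for the even number $n = 2q-2$. Since $q(p+1) \leq (p-2)(p+1) = p^2-p-2$, we have
\[ \kappa q - \left(2q-2+\frac{2}{p}\right) = \frac{2}{p^2}\left(p^2 - p - q(p+1)\right) > 0. \]
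For the last claim, take $R = \Sph_{(p)}$ and $z = p$.
\end{proof}

\section{The obstruction in arity \texorpdfstring{$p$}{p}} \label{sec:arity-p}

In this section $A$ is the ring of Definition~\ref{def:A} with $d = 0$, and we write $v$ for its generator. Since we work $p$-locally, $A_a \simeq \Sph$ for $0 \leq a < p$. So $(A/v)_r$ is contractible for $1 \leq r < p$, and $(A/v)_p \simeq B$. It follows that $T^n_r(A/v) \simeq *$ for $2 \leq r < p$, and that $\M^n_{p-1}(A/v)$ is contractible.

\begin{definition} \label{def:standard}
Let $R$ be a $p$-local $E_\infty$-ring, and let $v \in \pi_0R$. The \emph{standard structure} $\std \in \M^n_{p-1}(R/v)$ is obtained by base change from the unique structure on $A/v$. We write
\[ \theta^{(n)}: Y^n_p \to (A/v)_p \simeq B \]
for the obstruction to extending the structure on $A/v$ to arity $p$.
\end{definition}

By naturality, $\theta^{(n)}$ restricts to $\theta^{(1)}$ on $Y^1_p$. Moreover, the obstruction $\theta_p(\std)$ for $R/v$ is the composite
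\begin{equation} \label{eq:power} Y^n_p \xrightarrow{\;\theta^{(n)}\;} B \xrightarrow{\;P(v)\;} R \longrightarrow R/v. \end{equation}
Here $P(v)$ is the restriction of the total power operation $A_p \to R$ to the summand $B$ of $A_p = \Sigma^\infty_+B\Sigma_p$.

\begin{lemma} \label{lem:reduction}
For $v,w \in \pi_0R$, the reduction map $R/vw \to R/v$ refines to a map of $E_n^{\leq p-1}$-algebras between the standard structures.
\end{lemma}
\begin{proof}
Let $A'$ be the free $\Z^2$-graded $E_\infty$-ring on classes $v$ and $w$ of degree $0$ and of weights $(1,0)$ and $(0,1)$. Let $f: A'/vw \to A'/v$ be the reduction map. For $2 \leq r < p$, the three spectra on the right-hand side of (\ref{eq:arrow}) are spectra of maps from $\Sigma Y^n_r$ into
\[ (A'/vw)_{(r,r)}, \quad (A'/v)_{(r,r)} \quad \text{and} \quad (A'/v)_{(r,0)}. \]
All of these are contractible, since $A'_{(a,b)} \simeq \Sph$ is generated by $v^aw^b$ when $0 \leq a,b < p$. So $f$ has an $E_n^{\leq p-1}$-structure. The structures on its source and target are unique, and so are obtained by base change from $A/v$. We now base change from $A'$ to $R$.
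\end{proof}

We compute (\ref{eq:power}) over the $K(1)$-local sphere.

\begin{notation} \label{not:L}
Let $L$ be the $K(1)$-local sphere, and let $K$ be $p$-complete complex $K$-theory. Choose a positive integer $k$ that generates $\Z_p^\times$ topologically. By~\cite{bousfield}, there is a fibre sequence
\[ L \longrightarrow K \xrightarrow{\;\psi^k-1\;} K. \]
For $j > 0$, the group $\pi_{2j}L$ is zero. The group $\pi_{2j-1}L$ is cyclic of order $p^{1+v_p(j)}$ if $p-1$ divides $j$, and is zero otherwise. Here $v_p$ is the $p$-adic valuation. Given $q \geq 1$, we put
\[ \nu := 1+v_p(q). \]
Note that $\nu \leq q-1$ when $q \geq 2$.
\end{notation}

We recall from~\cite{atiyah} that $K^1(B\Sigma_p) = 0$, and that the values of characters at the identity and at a $p$-cycle identify
\[ K^0(B\Sigma_p) = \{(a,b) \in \Z_p^2 \; | \; a \equiv b \bmod p\}. \]
The operation $\psi^k$ acts trivially on this ring. So $L^0(B) = K^0(B)$ is the free $\Z_p$-module on the class $\lambda = (0,p)$. For a positive integer $v$, the total power operation on $v$ is represented by $(\mathbb{C}^v)^{\otimes p}$, which has character $(v^p,v)$. Thus
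\begin{equation} \label{eq:Pv} P(v) = \frac{v-v^p}{p} \, \lambda \quad \text{in $L^0(B)$}. \end{equation}

\begin{lemma} \label{lem:K}
Let $Y = Y^{2q-1}_p$, and let $\bar{\lambda} \in L^0(Y)$ be the pullback of $\lambda$ along the map $Y \to \Th_1 \simeq B$ of Proposition~\ref{prop:Y}.
\begin{enumerate}
  \item We have $K^{-1}(Y) \cong \Z_p$, on which $\psi^k$ acts by $k^{q(p-1)}$. The image $H$ of the boundary map $K^{-1}(Y) \to L^0(Y)$ is cyclic of order $p^\nu$.
  \item The group $L^0(Y)$ is generated by $\bar{\lambda}$ and $H$.
  \item The element $\bar{\lambda}$ has order exactly $p^q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the fibre sequence $Y \to \Th_1 \to \Th_{2q}$. The last term is the Thom spectrum of the complex representation $q(\rho \otimes \mathbb{C})$. So $K^1(\Th_{2q}) = 0$, and the Thom isomorphism identifies $K^0(\Th_{2q})$ with the group of pairs $(a,b)$ above.

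The Euler class of this representation has character $(0,p^q)$, because the product of the numbers $1-\zeta$, over the nontrivial $p$th roots of unity, is $p$. The operation $\psi^k$ multiplies the Thom class by the cannibalistic class. Its character is $k^{q(p-1)}$ at the identity, and $\prod_\zeta \left((1-\zeta^k)/(1-\zeta)\right)^q = 1$ at a $p$-cycle. Therefore the map $K^0(\Th_{2q}) \to K^0(\Th_1)$ and the action of $\psi^k$ on $K^0(\Th_{2q})$ are given, respectively, by
\[ (a,b) \mapsto (0,p^qb) \quad \text{and} \quad (a,b) \mapsto (k^{q(p-1)}a,b). \]

The kernel of the first map is $K^{-1}(Y)$. It consists of the pairs $(a,0)$ with $a \in p\Z_p$. Since $k^{q(p-1)}-1$ has valuation $\nu$, we get (1). The cokernel is $K^0(Y)$, and it is generated by the image of $\lambda$. The sequence $H \to L^0(Y) \to K^0(Y)$ is exact, so we get (2).

Finally, $L^0(\Th_{2q})$ is the group of $\psi^k$-invariants, which consists of the pairs $(0,b)$ with $b \in p\Z_p$. Its image in $L^0(\Th_1)$ is generated by $(0,p^{q+1}) = p^q\lambda$. That image is the kernel of $L^0(\Th_1) \to L^0(Y)$, which gives (3).
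\end{proof}

\begin{proposition} \label{prop:nonzero}
Let $q \geq 2$ and $n = 2q-1$. For the standard structure on $L/p^q$, the obstruction
\[ \theta_p(\std) \in [Y^n_p,L/p^q] \]
is nonzero.
\end{proposition}
\begin{proof}
Let $x = \lambda \circ \theta^{(n)} \in L^0(Y^n_p)$. By (\ref{eq:power}) and (\ref{eq:Pv}), the obstruction is a unit multiple of the image of $p^{q-1}x$ in $[Y^n_p,L/p^q]$. By Lemma~\ref{lem:K}, we can write $x = u\bar{\lambda} + h$ with $u \in \Z_p$ and $h \in H$.

We claim that $u$ is a unit. To see this, restrict to $Y^1_p \simeq S^{2p-3}$, for which $L^0(Y^1_p) \cong \Z/p$. The map $K^{-1}(Y^n_p) \to K^{-1}(Y^1_p)$ is zero, because $\psi^k$ acts on these torsion-free groups by different scalars. So $h$ restricts to zero. It is therefore sufficient to show that the restriction $\lambda \circ \theta^{(1)}$ of $x$ is nonzero.

An $E_1^{\leq p}$-algebra is an $A_p$-algebra, and $\Sph/p$ admits no $A_p$-structure by Toda's theorem~\cite{toda,angeltveit}. So the obstruction for the standard $E_1^{\leq p-1}$-structure on $\Sph/p$ is a nonzero element of $\pi_{2p-3}(\Sph/p)$. That group is generated by $\alpha_1$ and injects into $\pi_{2p-3}(L/p)$. By (\ref{eq:power}) and (\ref{eq:Pv}), the image of the obstruction there is the reduction of $(1-p^{p-1})\,\lambda \circ \theta^{(1)}$. This proves the claim.

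Since $\nu \leq q-1$, we have $p^{q-1}h = 0$. So $p^{q-1}x = up^{q-1}\bar{\lambda}$, which is nonzero by Lemma~\ref{lem:K}. The same lemma shows that $p^q$ annihilates $L^0(Y^n_p)$, so the map $L^0(Y^n_p) \to [Y^n_p,L/p^q]$ is injective.
\end{proof}

\section{Proof of the non-existence theorem} \label{sec:nonexistence}

Fix $q \geq 2$, and let $n = 2q-1$. We work in the $\infty$-category of $L$-modules, and write $Q_a := L/p^a$ and $Q := Q_q$. For $a \geq b$, the reduction map $Q_a \to Q_b$ is the identity on the bottom cell and has degree $p^{a-b}$ on the top cell.

By Proposition~\ref{prop:Y}, for $2 \leq r < p$ and any $L$-module $Z$, we have
\begin{equation} \label{eq:low} T^n_r(Q_a;Z) \simeq \Sigma^{-2q(r-1)}Z \quad \text{and} \quad T^{n-1}_r(Q_a;Z) \simeq *. \end{equation}
The groups $\pi_{2q(r-1)}Q$ can be nonzero, so Proposition~\ref{prop:nonzero} deals with only one of the possible structures in arities less than $p$. We compare the others with it by mapping to a smaller Moore spectrum. Put
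\[ g := \gcd(q,p-1) \quad \text{and} \quad b := q - (g-1)\nu. \]
Since $q$ is divisible by $gp^{\nu-1}$, we have $q \geq g\nu$. Therefore $b \geq \nu$.

\begin{lemma} \label{lem:descend}
For every $s \in \M^n_{p-1}(Q)$, the reduction map $f: Q \to Q_b$ refines to a map of $E_n^{\leq p-1}$-algebras $(Q,s) \to (Q_b,\std)$.
\end{lemma}
\begin{proof}
Call an integer $r$ with $2 \leq r \leq p-1$ \emph{critical} if $p-1$ divides $q(r-1)$. There are exactly $g-1$ critical integers. Let $a(r) := q - c\nu$, where $c$ is the number of critical integers that are at most $r$. We show by induction that the reduction map refines to a map of $E_n^{\leq r}$-algebras
\[ (Q,s) \to (Q_{a(r)},\std). \]
The case $r = 1$ is trivial, and the case $r = p-1$ is the lemma.

Suppose that we have such a map for $r-1$, and let $a = a(r-1)$. By Proposition~\ref{prop:maps} and (\ref{eq:low}), the obstruction to refining it lies in $\pi_{2q(r-1)}Q_a$. The even homotopy groups of $L$ vanish in positive degrees, so projection to the top cell embeds this group in $\pi_{2q(r-1)-1}L$.

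If $r$ is not critical, the latter group is zero and the map can be refined. If $r$ is critical, that group is cyclic of order $p^\nu$, since $r-1$ is prime to $p$. In that case the reduction map $Q_a \to Q_{a-\nu}$ induces zero on $\pi_{2q(r-1)}$, because it has degree $p^\nu$ on the top cell. It is also a map of $E_n^{\leq p-1}$-algebras, by Lemma~\ref{lem:reduction}. By Proposition~\ref{prop:maps}, the obstruction vanishes for the composite $Q \to Q_{a-\nu} = Q_{a(r)}$.
\end{proof}

\begin{proposition} \label{prop:independent}
For every $s \in \M^n_{p-1}(Q)$, we have $\theta_p(s) = \theta_p(\std)$ in $[Y^n_p,Q]$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:descend}, the structures $s$ and $\std$ on $Q$ lift to points $\tilde{s}$ and $\tilde{s}_0$ of $\M^n_{p-1}(f)$ that have the same image in $\M^n_{p-1}(Q_b)$. By Proposition~\ref{prop:tower}, the maps $\theta_p$ form a map from the first of the following squares to $\Omega^\infty\Sigma$ of the second:
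\[ \xymatrix{ \M^n_{p-1}(f) \ar[r] \ar[d] & \M^n_{p-1}(Q_b) \ar[d] & & T^n_p(f) \ar[r] \ar[d] & T^n_p(Q_b) \ar[d] \\ \M^{n-1}_{p-1}(f) \ar[r] & \M^{n-1}_{p-1}(Q_b) & & T^{n-1}_p(f) \ar[r] & T^{n-1}_p(Q_b). } \]
The two spaces in the bottom row of the first square are contractible, by (\ref{eq:arrow}) and (\ref{eq:low}). If we base that square at $\tilde{s}_0$, then $\tilde{s}$ therefore lifts to its total fibre. Subtracting $\theta_p(\tilde{s}_0)$ makes the map of squares pointed. It follows that $\theta_p(\tilde{s}) - \theta_p(\tilde{s}_0)$ lifts to $\pi_{-1}$ of the total fibre of the second square.

Let $J$ be the fibre of $f$. By (\ref{eq:arrow}), that total fibre is
\[ \fib\left(T^n_p(Q;J) \to T^{n-1}_p(Q;J)\right) \simeq \Sigma^{-1}\map(Y^n_p/Y^{n-1}_p,J). \]
By Proposition~\ref{prop:Y}, the cofibre $Y^n_p/Y^{n-1}_p$ is a sphere of dimension $m = 2q(p-1)-1$. We conclude that $\theta_p(s) - \theta_p(\std)$ is in the image of the composite
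\[ \pi_mJ \longrightarrow \pi_mQ \longrightarrow [Y^n_p,Q]. \]

Now $J \simeq L/p^{q-b}$, and the map $J \to Q$ has degree $p^b$ on the bottom cell. Since $\pi_{m-1}L = 0$, every element of $\pi_mJ$ comes from the group $\pi_mL \cong \Z/p^\nu$ on the bottom cell. Since $b \geq \nu$, the map $\pi_mJ \to \pi_mQ$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
The case $q = 1$ is Toda's theorem, so let $q \geq 2$, and suppose that $\Sph/p^q$ is an $E_{2q-1}$-algebra. The unit is not annihilated by $p^{q-1}$, since the identity map of $\Sph/p^q$ is not. So the unit generates $\pi_0(\Sph/p^q)$, and after applying an automorphism we may assume that it is the inclusion of the bottom cell.

Base change to $L$ gives a point of $\M^n(Q)$. Its image $s \in \M^n_{p-1}(Q)$ satisfies $\theta_p(s) = 0$, by Proposition~\ref{prop:tower}. This contradicts Propositions~\ref{prop:nonzero} and~\ref{prop:independent}.
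\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
An $E_n$-algebra is an $E_m$-algebra for each $m \leq n$. So the result follows from Corollary~\ref{cor:exist} and Theorem~\ref{thm:3}.
\end{proof}

\section{Compatibility with reduction maps, and other rings} \label{sec:compatibility}

By Theorem~\ref{thm:universal}, the proof of Theorem~\ref{thm:2} singles out one equivalence class of $E_n$-structures on $R/z^q$, and that class is preserved by base change along maps of $E_\infty$-rings. These structures are also compatible as $q$ varies.

\begin{proposition}
Suppose that $n$ and $q$ satisfy (\ref{eq:range}), and let $q' \geq q$. Then the reduction map $R/z^{q'} \to R/z^q$ refines to a map of $E_n$-algebras in $R$-modules, between the structures of Theorem~\ref{thm:2}.
\end{proposition}
\begin{proof}
Let $f: A/z^{q'} \to A/z^q$ be the reduction map. The pair $(n,q')$ also satisfies (\ref{eq:range}), so Proposition~\ref{prop:connected} applies to all three spectra on the right-hand side of (\ref{eq:arrow}). Hence $\pi_{-1}T^n_r(f) = 0$ for all $r \geq 2$, and $\M^n(f)$ is nonempty. The resulting structures on the source and target are those of Theorem~\ref{thm:universal}, by the connectedness statement there. We now base change to $R$.
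\end{proof}

\begin{corollary} \label{cor:LT}
Let $E$ be a Lubin--Tate theory of height $h$ at the prime $p$, and let $2 \leq q \leq p-2$. Then
\[ E/(p^q,u_1^q,\dots,u_{h-1}^q) \]
is an $E_{2q-2}$-algebra in $E$-modules.
\end{corollary}
\begin{proof}
The spectrum $E$ is an $E_\infty$-ring by the Goerss--Hopkins--Miller theorem. The quotient is the tensor product over $E$ of the modules $E/p^q$ and $E/u_i^q$, each of which is an $E_{2q-2}$-algebra by Corollary~\ref{cor:exist}.
\end{proof}

We finish by showing that, for general rings, the slope $\kappa$ in Theorem~\ref{thm:2} is within $2/p^2$ of the best possible.

\begin{proposition} \label{prop:limit}
Let $R$ be the free $E_\infty$-algebra over $H\F_p$ on a class $z$ of degree $0$, and let $q = p^i-1$ for some $i \geq 1$. Then $R/z^q$, with its standard unit, is not an $E_n$-algebra in $R$-modules for any $n > (2-2/p)(q+1)$.
\end{proposition}
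\begin{proof}
Let $j = p^i - p^{i-1}$, so that $2j = (2-2/p)(q+1)$. If $n > 2j$, the operation $Q^j$ is defined on classes of degree $0$ in any $E_n$-algebra over $H\F_p$. If $R/z^q$ were an $E_n$-algebra in $R$-modules, its unit map would commute with $Q^j$. So $Q^j(z^q)$ would map to zero in $\pi_*(R/z^q) = (\pi_*R)/z^q$.

By the Cartan formula, the coefficient of the monomial $z^{p(q-j)}(Q^1z)^j$ in $Q^j(z^q)$ is $\binom{q}{j}$. This is nonzero modulo $p$, because every base $p$ digit of $q$ is $p-1$. Since $p(q-j) = p^i-p < q$, the monomial is not divisible by $z^q$, which is a contradiction.
\end{proof}

\end{document}
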